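\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assu}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\E}{\mathbf{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Traces of resistance forms\\and localisation in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For a graph carrying a Cauchy random potential, we show that the mean quantum conductances are dominated by the trace of the graph's resistance form. From this we deduce that Green's functions decay exponentially in the resistance metric, at every energy and every strength of disorder. Applications include complete Anderson localisation on the Sierpi\'nski gasket and carpet, absence of absolutely continuous spectrum on every recurrent graph of bounded degree, a localisation length at most linear in the width of a strip, and a diffusive upper bound on transport in $\mathbb{Z}^d$. We also prove that, above an explicit energy, the generator of a randomly trapped random walk on a strongly recurrent graph has pure point spectrum.
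\end{abstract}

\section{Introduction}

A disordered medium on a graph is commonly described by the graph Laplacian together with a random time-change or a random potential. There are two basic questions about such a medium. The first concerns the long-time behaviour of the associated random walk. For strongly recurrent spaces, Croydon, Hambly and Kumagai \cite{CHK} showed that this is determined by the effective resistance metric and the speed measure. Their approach was extended in \cite{Cro}, and resistance estimates have since led to scaling limits on carpets \cite{CC} and planar critical percolation clusters \cite{DMMY}; see also \cite{CJQ}.

Scaling limits see only the bottom of the spectrum. The second question concerns the rest of it: are the eigenfunctions at a given energy localised? This question is as old as the study of diffusion on fractals. Building on \cite{AALR,AO}, Rammal and Toulouse \cite{RT} predicted that any amount of disorder localises all eigenfunctions when the spectral dimension is below two, that is, when resistance grows with distance. For wires, Thouless \cite{Tho} had predicted that localisation sets in at the length where the classical resistance reaches a fixed threshold.

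Localisation has been proved at large disorder and near spectral edges \cite{FS,AM} (see \cite{SWZ} for the gasket), and at all energies on the line and on strips \cite{KS,KLS}. The bounds of \cite{Bou,BGV} on the localisation length in a strip are at least exponential in its width, while polynomial bounds are known for band matrices \cite{Sch,Dro}. For certain antitrees, the transition is known to occur at two-dimensional growth \cite{Sad}. We know of no proof of localisation at all energies on a fractal such as the carpet, nor of any general bound on quantum conductance by classical conductance. The aim of this article is to prove both for Cauchy disorder, and so to show that the resistance metric governs the second question as well as the first.

We start by fixing the objects of study. Let $G=(V,E)$ be a finite or countable connected graph with degrees bounded by $D$. Its resistance form and resistance metric are
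\[
\cE(f)=\sum_{\{x,y\}\in E}(f(x)-f(y))^2,\qquad
R(x,y)=\sup_{0<\cE(f)<\infty}\frac{(f(x)-f(y))^2}{\cE(f)},
\]
and $L$ is the non-negative operator on $\ell^2(V)$ associated with $\cE$. We identify a function on $V$ with the operator of multiplication by it.

\begin{assu}\label{a1}
We have $H=L+b+\delta\omega$, where $\delta>0$, $b:V\to\mathbb{R}$ is arbitrary, and $(\omega_x)_{x\in V}$ are independent standard Cauchy random variables.
\end{assu}

The case $b=0$ is the Lloyd model \cite{Llo}. No bound below depends on $b$ unless stated, so $b$ may be any random field independent of $\omega$.

For $\lambda\in\mathbb{R}$ and $\eta:V\to[0,\infty)$, write $g_{\lambda+i\eta}(x,y)$ for the matrix entries of $(H-\lambda-i\eta)^{-1}$. On a finite graph this inverse exists almost surely. The number $4\eta_x\eta_y|g_{\lambda+i\eta}(x,y)|^2$ is the probability of transmission at energy $\lambda$ between leads of strengths $\eta_x$ and $\eta_y$ attached at $x$ and $y$. Our first main result is a form of Ohm's law for these probabilities.

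\begin{thm}\label{main1}
Suppose Assumption \ref{a1} holds. If $G$ is infinite, suppose also that $\eta$ is bounded away from $0$ and $\infty$. Then, for every $\lambda\in\mathbb{R}$ and $f:V\to\mathbb{R}$,
\begin{equation}\label{ohm}
\E\sum_{\{x,y\}\subseteq V}\eta_x\eta_y\,|g_{\lambda+i\eta}(x,y)|^2\,(f(x)-f(y))^2\leq\delta^{-2}\cE(f).
\end{equation}
\end{thm}

The left-hand side involves $f$ only on the support of $\eta$. So $\cE$ may be replaced by its trace on that set, which is the form of the random walk time-changed by $\eta$. In particular, suppose $\eta$ is supported on the union of disjoint sets $A$ and $A'$. Then the mean Landauer conductance between $A$ and $A'$, which is the total transmission from one to the other, is at most $4\delta^{-2}$ times their effective conductance.

Our second result turns this into exponential decay. Set
\[
T:=1+512\,\delta^{-2}.
\]
For a bounded open interval $I$, let $Q_I(x,y)$ be the total variation on $I$ of the spectral measure of $H$ associated with $\one_x$ and $\one_y$. This dominates $\sup_t|\langle\one_y,e^{-itH}\one_I(H)\one_x\rangle|$.

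\begin{thm}\label{main2}
Suppose Assumption \ref{a1} holds, and let $x,y\in V$.\\
(a) If $G$ is finite, then for every $\lambda\in\mathbb{R}$,
\[
\E|g_\lambda(x,y)|^{1/2}\leq 8\,\delta^{-1/2}\,2^{-R(x,y)/T}.
\]
(b) Whether or not $G$ is finite,
\[
\E Q_I(x,y)\leq(16|I|/\delta)^{2/3}\,2^{-2R(x,y)/3T}.
\]
\end{thm}

For the spectral consequences, let $B_R(x,r):=\{y\in V:R(x,y)<r\}$.

\begin{cor}\label{maincor}
Suppose Assumption \ref{a1} holds.\\
(a) If $G$ is recurrent, then almost surely $H$ has no absolutely continuous spectrum.\\
(b) If $|B_R(x,r)|\leq e^{o(r)}$ as $r\to\infty$ for some $x$, then almost surely the spectrum of $H$ is pure point.
\end{cor}

The volume condition in (b) is much weaker than the uniform volume doubling assumed in \cite{CHK}. These results are proved in Section \ref{proofsec}, after the preliminaries of Section \ref{prelimsec}. Section \ref{latsec} treats lattices and fractals, and includes a diffusive bound in every dimension (Proposition \ref{diffusive}). In Section \ref{trapsec} we turn to a time-changed process: the Bouchaud trap model with a dangling segment at each vertex. This is a randomly trapped random walk of the kind introduced in \cite{BCCR}, whose study on fractals is proposed in \cite{CHK}. Proposition \ref{trapresult} shows that its generator has pure point spectrum above an explicit energy.

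The graphical Sierpi\'nski carpet illustrates the scope of the results. The sets that separate large regions of it have unbounded size, so one-dimensional methods are unavailable, and at small $\delta$ there is no large parameter. All that we need to know about it is that its resistance grows as a power of the distance. Theorem \ref{main2} then gives dynamical localisation at every energy, for every $\delta>0$.

The proof rests on an exact identity. Following Lloyd \cite{Llo}, we regard a Cauchy variable that has not yet been revealed as an absorbing lead. Following B\"uttiker \cite{But}, we regard the transmission probabilities between leads as the conductances of an electrical network. Revealing one variable then changes this network, on average, to its trace on the remaining leads. For a single lead, this agreement between a voltage probe and an average over a uniform phase is known in the physics literature \cite{PSFB}. What we add is to iterate it over all vertices, which makes the energy of each test function a supermartingale, and to combine this with a choice of lead that makes the resulting bound multiplicative. The passage from Green's functions to spectra follows \cite{Aiz,SW}.

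Finally, we note what is not proved. The Cauchy component of the disorder is essential to the argument, although Section \ref{trapsec} shows that it may be absent from a small density of vertices. Thus we do not treat bounded potentials, or the Bouchaud trap model without the dangling segments. On $\mathbb{Z}^2$ we obtain singular spectrum and power-law decay, but not pure point spectrum at small $\delta$.

\section{Preliminaries}\label{prelimsec}

Throughout this section $G$ is finite.

\subsection{Resistance forms and traces}

Symmetric non-negative conductances $(c_{ab})$ on a finite set $J$ define a form
\[
\cC(f)=\frac12\sum_{a,b\in J}c_{ab}(f(a)-f(b))^2.
\]
Its trace on $J\setminus\{j\}$ is obtained by minimising over $f(j)$. The trace is the form with conductances
\begin{equation}\label{starmesh}
c_{ab}+\frac{c_{aj}c_{jb}}{\sum_{a'\neq j}c_{a'j}},
\end{equation}
where the second term is read as zero if its denominator vanishes.

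For $B\subseteq V$, let $\mathcal{F}_B$ be the space of functions that are constant along each edge with an endpoint in $B$. Define $R_B$ in the same way as $R$, but with the supremum restricted to $\mathcal{F}_B$ (an empty supremum being zero). Thus $R_B$ is the resistance after these edges have been shorted, and $R_\emptyset=R$. For $s<t$, let $\phi_{s,t}$ be the function that is $0$ on $(-\infty,s]$, is $1$ on $[t,\infty)$, and is affine in between.

\begin{lemma}\label{voltage}
For $x,y\in V$ there exists $u\in\mathcal{F}_B$ with $u(x)=0$ and $u(y)=\cE(u)=R_B(x,y)$, such that $\cE(\phi_{s,t}\circ u)\leq(t-s)^{-1}$ for all $s<t$. Moreover, $u$ changes by at most $1$ along each edge.
\end{lemma}

\begin{proof}
By the Riesz representation theorem, there is a $u\in\mathcal{F}_B$ with $u(x)=0$ and $\cE(u,f)=f(y)-f(x)$ for all $f\in\mathcal{F}_B$. Hence $u(y)=\cE(u)=R_B(x,y)$. The function $\phi=\phi_{s,t}$ is non-decreasing with Lipschitz constant $(t-s)^{-1}$, so
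\[
(t-s)\,\cE(\phi\circ u)\leq\cE(u,\phi\circ u)=\phi(u(y))-\phi(u(x))\leq1.
\]
If $s<t$ are the values of $u$ at the two ends of an edge, then $\cE(\phi\circ u)\geq1$, and so $t-s\leq1$.
\end{proof}

\subsection{Open systems}

\begin{defn}
An \emph{open system} consists of a matrix $K$, equal to $L$ plus a real diagonal matrix, and a finite set $J$ of \emph{leads}. Each lead $j$ has a position $x_j\in V$ and a strength $\eta_j>0$, and several leads may share a position. With $W$ the $V\times J$ matrix whose $j$th column is $\sqrt{\eta_j}\,\one_{x_j}$, we require $K-iWW^*$ to be invertible, and we set
\[
g:=(K-iWW^*)^{-1},\qquad S:=I+2iW^*gW.
\]
The \emph{network} of the system is the form $\cC$ on $J$ with conductances $c_{ab}=|S_{ab}|^2$.
\end{defn}

For $a\neq b$ we have $c_{ab}=4\eta_a\eta_b|g(x_a,x_b)|^2$. Both $g$ and $S$ equal their transposes. The resolvent identity gives
\begin{equation}\label{ward}
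\im g:=\frac{g-g^*}{2i}=g^*WW^*g,\qquad\text{and so}\qquad
\im g(x,x)=\sum_{j\in J}\eta_j|g(x_j,x)|^2.
\end{equation}
It follows that $S$ is unitary. In particular, $\|W^*gW\|\leq1$ and $\sum_a c_{aj}=1$.

To \emph{close} the lead $j$ at $t\in\mathbb{R}$ is to remove it from $J$ and add $\eta_jt$ to $K(x_j,x_j)$. In other words, the term $-i\eta_j$ in $K-iWW^*$ is replaced by $\eta_jt$. The determinant is affine in $t$ and non-zero at $t=-i$, so the result is an open system for all but at most one $t$. We say that leads are closed \emph{at random} if the values of $t$ are independent standard Cauchy variables. A prime denotes the system after closing.

A null vector of a matrix of the form $K-iWW^*$ is annihilated by $W^*$. It therefore remains a null vector whatever is put in place of $-i\eta_j$. Consequently, invertibility is preserved when a closed lead is reopened, and also when $-i\eta_j$ is replaced by $\eta_jt$ with $\im t<0$.

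The following is a version of Lloyd's averaging formula.

\begin{lemma}\label{lloyd}
Let $\Phi$ be harmonic in a neighbourhood of the closed upper half-plane, and non-negative on that half-plane. If some leads are closed at random, then $\E\Phi(g'(x,x))\leq\Phi(g(x,x))$ for each $x\in V$.
\end{lemma}

\begin{proof}
It is enough to close one lead. As a function of $t$, the entry $g'(x,x)$ is holomorphic on $\{\im t<0\}$, and has non-negative imaginary part there by \eqref{ward}. So $\Phi(g'(x,x))$ is a non-negative harmonic function of $t$. Its value at $-i$ is $\Phi(g(x,x))$, and this dominates the Poisson integral of its boundary values. The Poisson kernel at $-i$ is the standard Cauchy density.
\end{proof}

\section{Domination and decay}\label{proofsec}

\subsection{Closing leads}

We begin with the identity that links scattering to traces.

\begin{propn}\label{trace}
If one lead $j$ is closed at random, then $\E\,\cC'$ is the trace of $\cC$ on $J\setminus\{j\}$. Consequently, if any set of leads is closed at random, then $\E\,\cC'(f)\leq\cC(f)$ for every $f:J\to\mathbb{R}$, where $f$ is restricted to the remaining leads on the left-hand side.
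\end{propn}

\begin{proof}
Write $M=W^*gW=(S-I)/2i$. Closing $j$ at $t$ adds $(t+i)\eta_j$ to one diagonal entry of $g^{-1}$. So, for $a,b\neq j$,
\[
M'_{ab}=M_{ab}-\frac{(t+i)M_{aj}M_{jb}}{1+(t+i)M_{jj}}.
\]
Put $\zeta=(t+i)/(t-i)$, which is uniformly distributed on the unit circle. Then
\begin{equation}\label{denominator}
1+(t+i)M_{jj}=-\frac{t-i}{2i}\,(1-\zeta S_{jj}),
\end{equation}
and hence
\[
S'_{ab}=S_{ab}+\frac{\zeta}{1-\zeta S_{jj}}\,S_{aj}S_{jb}.
\]
If $|S_{jj}|=1$, then $S_{aj}=0$ for all $a\neq j$, and nothing changes. Otherwise $\zeta/(1-\zeta S_{jj})=\sum_{n\geq1}\zeta^nS_{jj}^{n-1}$ has mean zero and mean square modulus $(1-c_{jj})^{-1}$. Thus
\[
\E c'_{ab}=c_{ab}+\frac{c_{aj}c_{jb}}{1-c_{jj}}.
\]
Since $1-c_{jj}=\sum_{a\neq j}c_{aj}$, this is \eqref{starmesh}. The trace is defined by minimising over $f(j)$, so the second claim follows by induction.
\end{proof}

Next we compare the network with $\cE$, in the situation where there are leads wherever the test function varies. A function $f$ on $V$ defines one on $J$ by $f(j):=f(x_j)$.

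\begin{lemma}\label{initial}
Suppose that both endpoints of each edge along which $f$ is non-constant carry a lead of strength $\delta$. Then
\[
\cC(f)\leq4\min\{\delta^{-1},\|\im g\|\}^2\,\cE(f).
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto these endpoints, so that $[L,f]=\Pi[L,f]\Pi$. Diagonal matrices commute with $f$, and $Wf=fW$. Therefore
\[
[S,f]=2iW^*[g,f]W=-2i\,(W^*g\Pi)\,[L,f]\,(\Pi gW).
\]
The squared Hilbert--Schmidt norms of $[S,f]$ and $[L,f]$ are $2\cC(f)$ and $2\cE(f)$. As $\Pi gW$ is the transpose of $W^*g\Pi$, we obtain $\cC(f)\leq4\|W^*g\Pi\|^4\cE(f)$.

The non-zero columns of $\sqrt{\delta}\,W^*g\Pi$ are distinct columns of $W^*gW$, whose norm is at most $1$. So $\|W^*g\Pi\|^2\leq\delta^{-1}$. Also $\|W^*g\|^2=\|\im g\|$ by \eqref{ward}.
\end{proof}

\subsection{Finite case}

\begin{proof}[Proof of Theorem \ref{main1} for finite $G$]
Take $K=L+b-\lambda$. Attach a lead of strength $\delta$ to every vertex, and a second lead of strength $\eta_x$ to every $x$ with $\eta_x>0$. This is an open system, and $\cC(f)\leq4\delta^{-2}\cE(f)$ by Lemma \ref{initial}. Now close the first lead at each $x$ at the value $\omega_x$. The resulting matrix is $H-\lambda-i\eta$, so $\E\,\cC'(f)$ is four times the left-hand side of \eqref{ohm}. Proposition \ref{trace} completes the proof.
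\end{proof}

We prove Theorem \ref{main2}(a) in a more general form, which allows a set $B$ of vertices with no Cauchy variable. The theorem is the case $B=\emptyset$.

\begin{propn}\label{decay}
Let $G$ be finite, $B\subseteq V$ and $H=L+b+\delta\omega\one_{V\setminus B}$. Suppose that $H-\lambda$ is almost surely invertible. Then, for $x,y\in V\setminus B$,
\[
\E|g_\lambda(x,y)|^{1/2}\leq8\,\delta^{-1/2}\,2^{-R_B(x,y)/T}.
\]
\end{propn}

\begin{proof}
For $U\subseteq V\setminus B$, consider the open system obtained from $H-\lambda$ by replacing $\delta\omega_z$ by $-i\delta$ for each $z\in U$. Let $g_U$ be its inverse, and set
\[
m_U:=g_U(x,x),\qquad Y_U:=\im m_U=\delta\sum_{z\in U}|g_U(z,x)|^2.
\]
Passing from $U$ to a subset amounts to closing leads at random. By Lemma \ref{lloyd} and Jensen's inequality, this does not increase $\E Y_U^{1/4}$. Moreover $Y_{V\setminus B}\leq\delta^{-1}$, because $\|W^*gW\|\leq1$ and $x$ carries a lead.

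Let $u$ be as in Lemma \ref{voltage}, put $n=\lfloor R_B(x,y)/T\rfloor$, and define
\[
U_j:=\{z\in V\setminus B:\ u(z)\geq jT\},\qquad 1\leq j\leq n.
\]
The main step is to show that
\begin{equation}\label{step}
\E Y_{U_{j+1}}^{1/4}\leq\tfrac12\,\E Y_{U_j}^{1/4},\qquad1\leq j<n.
\end{equation}
Condition on the variables $\omega_z$ with $z\notin U_j$. Write $m,Y$ for the quantities associated with $U_j$, which are now fixed, and $m',Y'$ for those associated with $U_{j+1}$. If $Y=0$, then $Y'=0$ almost surely by Lemma \ref{lloyd}. So assume $Y>0$.

Modify the system associated with $U_j$ by adding $-1/\bar m$ to the diagonal entry at $x$. This changes $K$ by a real number, and attaches a new lead of strength $Y/|m|^2$ at $x$. The modified matrix is invertible, since $1-m/\bar m\neq0$.

Take $f=\phi_{jT+1,(j+1)T}\circ u$. If $f$ is non-constant along an edge, then neither endpoint is in $B$, because $u\in\mathcal{F}_B$. One endpoint has $u>jT+1$, so both have $u>jT$, and both lie in $U_j$. Lemmas \ref{initial} and \ref{voltage} therefore give
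\[
\cC(f)\leq\frac{4}{\delta^2(T-1)}=\frac1{128}.
\]

Now close the leads in $U_j\setminus U_{j+1}$. By the rank-one formula, the $x$th column of the inverse becomes $g_{U_{j+1}}(\cdot,x)/(1-m'/\bar m)$. Since $f(x)=0$ and $f=1$ on $U_{j+1}$,
\[
\cC'(f)=\frac{4Y}{|m|^2}\cdot\frac{Y'}{|1-m'/\bar m|^2}=\frac{Y'}{Y|\Theta|^2},
\qquad\text{where}\quad\Theta:=\frac{m'-\bar m}{2iY}.
\]
By Proposition \ref{trace}, the conditional expectation of $\cC'(f)$ is at most $1/128$.

As a function of $m'$, the quantity $\Theta$ is holomorphic, has real part at least $1/2$ on the closed upper half-plane, and equals $1$ at $m'=m$. Hence $|\Theta|^{2/3}\leq2\re(\Theta^{2/3})$, and Lemma \ref{lloyd} shows that the conditional expectation of $|\Theta|^{2/3}$ is at most $2$. By H\"older's inequality, the conditional expectation of
\[
(Y'/Y)^{1/4}=\cC'(f)^{1/4}\,|\Theta|^{1/2}
\]
is at most $128^{-1/4}\,2^{3/4}=1/2$. This proves \eqref{step}.

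If $n\geq1$, then $y\in U_n$. So, for every $n\geq0$,
\[
\delta^{1/4}\,\E|g_{\{y\}}(y,x)|^{1/2}=\E Y_{\{y\}}^{1/4}\leq\delta^{-1/4}\,2^{-(n-1)}.
\]
It remains to close the lead at $y$. By the rank-one formula and \eqref{denominator},
\[
|g_\lambda(y,x)|\leq\frac{2\,|g_{\{y\}}(y,x)|}{|1-\zeta s|},
\]
where $|s|\leq1$, and $\zeta$ is uniform on the unit circle and independent of $s$ and $g_{\{y\}}$. Since $|1-\zeta s|^{-1/2}\leq\sqrt2\,\re(1-\zeta s)^{-1/2}$, the mean of $|1-\zeta s|^{-1/2}$ over $\zeta$ is at most $\sqrt2$. Thus $\E|g_\lambda(x,y)|^{1/2}\leq4\delta^{-1/2}2^{-n}$, and the result follows as $n\geq R_B(x,y)/T-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(b) for finite $G$]
This is the argument of \cite{Aiz}, which we include to obtain a bound independent of $b$. By Schur's complement formula,
\[
g_\lambda(x,x)=\frac1{\delta\omega_x-\Sigma(\lambda)},\qquad g_\lambda(y,x)=q(\lambda)\,g_\lambda(x,x),
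\]
where $\Sigma$ and $q$ are real rational functions that do not depend on $\omega_x$, and $\Sigma'\geq1$. Almost surely, the spectral measure associated with $\one_x$ and $\one_y$ gives mass $q(\lambda)/\Sigma'(\lambda)$ to each root of $\Sigma(\lambda)=\delta\omega_x$, and has no other mass. Define
\[
Z_s:=\sum_{\lambda\in I:\ \Sigma(\lambda)=\delta\omega_x}\frac{|q(\lambda)|^s}{\Sigma'(\lambda)}.
\]
Then $Q_I(x,y)=Z_1$. If $P_\lambda$ denotes the eigenprojection, each term of $Z_2$ equals $|\langle\one_y,P_\lambda\one_x\rangle|^2/\|P_\lambda\one_x\|^2\leq\|P_\lambda\one_y\|^2$, so $Z_2\leq1$. H\"older's inequality then gives $Z_1\leq Z_{1/2}^{2/3}$.

Let $p$ be the density of $\delta\omega_x$. By a change of variables, the mean of $Z_{1/2}$ over $\omega_x$ is $\int_I|q|^{1/2}p(\Sigma)\,d\lambda$. For real $a$, using $\mathbf{P}(|\omega_x|\leq1)=1/2$,
\[
p(a)\leq\delta^{-1/2}(|a|+\delta)^{-1/2}\leq2\delta^{-1/2}\,\E|\delta\omega_x-a|^{-1/2}.
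\]
Hence, by part (a),
\[
\E Z_{1/2}\leq2\delta^{-1/2}\int_I\E|g_\lambda(x,y)|^{1/2}\,d\lambda\leq16\,\delta^{-1}|I|\,2^{-R(x,y)/T}.
\]
Jensen's inequality completes the proof.
\end{proof}

\subsection{Infinite case}

Since $L$ is bounded, $H$ is self-adjoint and the finitely supported functions form a core for it. Let $\Lambda$ run through an increasing sequence of finite connected sets that exhausts $V$, and let $H_\Lambda$ be the compression of $H$ to $\ell^2(\Lambda)$. It satisfies Assumption \ref{a1} on the induced subgraph, with a different $b$. The form and metric of this subgraph satisfy $\cE_\Lambda\leq\cE$ and $R_\Lambda\geq R$.

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}(b) for infinite $G$]
The operators $(H_\Lambda-\lambda-i\eta)^{-1}$ have norm at most $1/\inf\eta$. They converge to $(H-\lambda-i\eta)^{-1}$ on the image of the core under $H-\lambda-i\eta$, which is dense, and so they converge strongly. Fatou's lemma now gives \eqref{ohm}.

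Taking $\eta$ constant shows that the spectral measures converge weakly. Total variation on an open interval is lower semicontinuous under weak convergence, so Fatou's lemma also gives Theorem \ref{main2}(b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
(a) Fix $x\in V$ and $\varepsilon>0$. By recurrence, there is a function $f$ with finite support $A$ such that $f(x)=1$ and $\cE(f)\leq\varepsilon$. Apply Theorem \ref{main1} with $\eta=\kappa+\one_x$, where $\kappa>0$ is a constant, and keep only the pairs $\{x,y\}$ with $y\notin A$. By the rank-one formula, this gives
\[
\E\left[\frac{\kappa\sum_{y\notin A}|g_{\lambda+i\kappa}(x,y)|^2}{|1-ig_{\lambda+i\kappa}(x,x)|^2}\right]\leq\delta^{-2}\varepsilon.
\]
We have $\kappa\sum_{y\in V}|g_{\lambda+i\kappa}(x,y)|^2=\im g_{\lambda+i\kappa}(x,x)$. For Lebesgue-almost every $\lambda$, almost surely all the limits $g_{\lambda+i0}(x,y)$ exist and are finite, and then the terms with $y\in A$ vanish as $\kappa\to0$. By Fatou's lemma,
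\[
\E\left[\frac{\im g_{\lambda+i0}(x,x)}{|1-ig_{\lambda+i0}(x,x)|^2}\right]\leq\delta^{-2}\varepsilon.
\]
As $\varepsilon$ is arbitrary, almost surely $\im g_{\lambda+i0}(x,x)=0$ for almost every $\lambda$. So the spectral measure of $\one_x$ is singular, for every $x$.

(b) The volume condition holds for every $x$ if it holds for one. Together with Theorem \ref{main2}(b), it gives $\sum_yQ_I(x,y)<\infty$ almost surely. The orbit $(e^{-itH}\one_I(H)\one_x)_{t\in\mathbb{R}}$ is then relatively compact in $\ell^2(V)$. By the RAGE theorem (see \cite{AW}), a vector with relatively compact orbit lies in the pure point subspace. Now let $x$ range over $V$, and let $I$ increase to $\mathbb{R}$.
\end{proof}

\begin{rem}
The constant in \eqref{ohm} cannot be improved. On a single edge with $\eta\equiv\varepsilon\delta$, the ratio of the two sides tends to $(1+\varepsilon)^{-2}$ as $\delta\to\infty$. Note also that the symmetry of $S$ is needed for the trace to be a minimum of energies. The argument therefore does not apply in a magnetic field.
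\end{rem}

\section{Lloyd model on lattices and fractals}\label{latsec}

We first show that transport in the Lloyd model is at most diffusive, in every dimension and for every $\delta>0$. The first bound below says that the Kubo conductivity is finite.

\begin{propn}\label{diffusive}
Let $G=\mathbb{Z}^d$ and $b=0$. There is a constant $C$, depending only on $d$, such that for all $\lambda\in\mathbb{R}$ and all constants $\eta,\tau>0$,
\[
\eta^2\sum_y|y|^2\,\E|g_{\lambda+i\eta}(0,y)|^2\leq C\delta^{-2},
\]
\[
\frac1\tau\int_0^\infty e^{-t/\tau}\sum_y|y|^2\,\E|\langle\one_y,e^{-itH}\one_0\rangle|^2\,dt\leq C(\delta^{-2}+\delta^{-1})\,\tau.
\]
\end{propn}

\begin{proof}
Compressions of $L$ have spectrum in $[0,4d]$. So, in the proof of Theorem \ref{main1}, the system with all leads open satisfies
\[
\|\im g\|\leq a(\lambda):=\frac{\delta+\eta}{\operatorname{dist}(\lambda,[0,4d])^2+(\delta+\eta)^2}\leq\delta^{-1}.
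\]
By Lemma \ref{initial}, \eqref{ohm} holds with $a(\lambda)^2$ in place of $\delta^{-2}$.

Take $f(x)=x_1\chi(x/N)$, where $\chi$ is smooth, compactly supported and equal to $1$ on $[-2,2]^d$. Then $\cE(f)\leq CN^d$. On the left-hand side, keep the pairs $\{x,x+y\}$ with $x,y\in[-N,N]^d$, and use translation invariance. Dividing by $N^d$, letting $N\to\infty$ and summing over the coordinates gives
\[
\eta^2\sum_y|y|^2\,\E|g_{\lambda+i\eta}(0,y)|^2\leq Ca(\lambda)^2.
\]
This proves the first claim. For the second, set $\eta=1/2\tau$. Plancherel's identity gives
\[
\frac1\tau\int_0^\infty e^{-t/\tau}|\langle\one_y,e^{-itH}\one_0\rangle|^2\,dt=\frac\eta\pi\int_{\mathbb{R}}|g_{\lambda+i\eta}(0,y)|^2\,d\lambda,
\]
and we have $\int a(\lambda)^2\,d\lambda\leq4d\delta^{-2}+\pi/2\delta$.
\end{proof}

\begin{example}\label{examples}
In each of the following, $\delta>0$ is arbitrary.

\noindent(i) On the graphical Sierpi\'nski gasket and the graphical planar Sierpi\'nski carpet, balls grow polynomially and $R(x,y)\asymp|x-y|^\beta$ for some $\beta>0$; for the carpet, see \cite{BB,BCK}. Hence the spectrum is pure point, and $\E Q_I(x,y)\leq C\exp(-c|x-y|^\beta)$. This confirms the prediction of \cite{RT} for Cauchy disorder.

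\noindent(ii) On a tree, $R$ is the graph distance. So the spectrum is pure point on every bounded-degree tree of subexponential growth. This includes the Vicsek tree and every subtree of $\mathbb{Z}^d$, such as a component of the uniform spanning forest.

\noindent(iii) On $\mathbb{Z}\times G_0$, where $G_0$ is a connected graph with $w$ vertices, $R(x,y)\geq|x_1-y_1|/w$. So the localisation length is at most an absolute constant times $(1+\delta^{-2})w$. The dependence on $w$ is that predicted in \cite{Tho}.

\noindent(iv) On $\mathbb{Z}^2$, and on each of its connected subgraphs, there is no absolutely continuous spectrum. Moreover $R(x,y)\geq c\log|x-y|$, so $\E Q_I(x,y)$ decays at least as a power of $|x-y|$.
\end{example}

\section{Randomly trapped random walk}\label{trapsec}

We now consider a time-changed process. Give each $x\in V$ a mass $\xi_x$, and attach to it an interval $[0,\ell_x]$, called its \emph{tooth}, by identifying $0$ with $x$. Fix $\theta>0$. On the resulting space, take the form and the speed measure
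\[
\cE(f)+\theta\sum_{x\in V}\int_0^{\ell_x}f_x'(s)^2\,ds,\qquad
\nu=\sum_{x\in V}\xi_x\delta_x+\theta\cdot(\text{Lebesgue measure on the teeth}),
\]
where $f_x$ is the restriction of $f$ to the tooth at $x$. Let $\cL\geq0$ be the associated operator on $L^2(\nu)$. The corresponding process has as its trace on $V$ the Bouchaud trap model with landscape $\xi$, and is further delayed by excursions into the teeth. When $\theta$ is small, the teeth are a weak perturbation.

\begin{assu}\label{a2}
For some $x\in V$ and $C,a<\infty$, we have $|B_R(x,r)|\leq Cr^a$ for all $r\geq1$. The families $(\xi_x)$ and $(\ell_x)$ are independent, and each is i.i.d.\ with a finite moment of some positive order. Moreover $\xi_x\geq1$, and $\ell_x$ has a density $\rho$ whose total variation $\|\rho\|$ on $\mathbb{R}$ is finite.
\end{assu}

The operator $\cL$ is a direct sum of operators, one for each vertex together with its tooth, plus the bounded operator $\xi^{-1}L$. Let $e_x=\xi_x^{-1}\one_x$, so that $\langle f,e_x\rangle=f(x)$ in $L^2(\nu)$. Suppose no $\cos k\ell_y$ vanishes. Then a function $\psi\in L^2(\nu)$ solves $(\cL-k^2)\psi=e_x$ if and only if
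\begin{equation}\label{reduce}
\psi_y(s)=\psi(y)\,\frac{\cos k(\ell_y-s)}{\cos k\ell_y}\quad(y\in V),\qquad
\left(L-k^2\xi-\theta k\tan k\ell\right)\psi=\one_x\quad\text{on }V.
\end{equation}
The tangent of a uniform angle is a standard Cauchy variable, and this is the link with the earlier sections. Let $\varepsilon\in(0,1)$ be a small constant depending only on $D$, to be fixed below, and set
\[
k_0:=\pi\|\rho\|/\varepsilon.
\]
For finite connected $\Lambda\ni x$, let $\psi^\Lambda$ solve the second equation of \eqref{reduce} compressed to $\Lambda$. This exists almost surely, because given $\xi$ the diagonal entries are independent and have densities. Extend $\psi^\Lambda$ by zero to $V$, and to the teeth by the first equation.

\begin{lemma}\label{trapdecay}
Suppose Assumption \ref{a2} holds, and let $k>k_0$ and $p\geq1$. There is a constant $C$, independent of $\Lambda$, $x$ and $y$, such that
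\[
\E|\psi^\Lambda(y)|^{1/2}\leq C(1+R(x,y))^{-p}.
\]
\end{lemma}

\begin{proof}
The density of $k\ell_z$ modulo $\pi$ is $k^{-1}\sum_n\rho((\cdot+n\pi)/k)$. This is a Riemann sum that differs from $1/\pi$ by at most $\|\rho\|/k$, so it lies between $(1-\varepsilon)/\pi$ and $(1+\varepsilon)/\pi$.

By the upper bound, we may take the angles at $x$ and $y$ to be uniform, at the cost of a factor $(1+\varepsilon)^2$. By the lower bound, we may generate the other angles as follows. Place each vertex in a set $B$ independently with probability $\varepsilon$. Outside $B$ take the angle to be uniform, and on $B$ draw it from the remaining part of its law. Conditioning on $\xi$, on $B$ and on the angles in $B$, Proposition \ref{decay} with $\delta=\theta k$ gives
\begin{equation}\label{shorted}
\E|\psi^\Lambda(y)|^{1/2}\leq C\,\E\,2^{-R_B(x,y)/T},
\end{equation}
where $R_B$ is computed in $\Lambda$.

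Let $\cK(z)$ be the cluster of $z$ formed by the edges that have an endpoint in $B$. If $|\cK(z)|\geq n$, then $z$ lies in a connected set of $n$ vertices of which at least $(n-1)/D$ are in $B$. At most $(eD)^n$ connected sets of size $n$ contain $z$, so this has probability at most $(2eD)^n\varepsilon^{(n-1)/D}$. Fix $\varepsilon$ so that this is at most $Ce^{-n}$.

Let $u$ be the function of Lemma \ref{voltage} for $\Lambda$ with no edges shorted, and write $r=u(y)=R_\Lambda(x,y)\geq R(x,y)$. Define $\hat u(z)=\min_{\cK(z)}u$, so that $\hat u\in\mathcal{F}_B$. By the Cauchy--Schwarz inequality, $(u(z)-\hat u(z))^2$ is at most $|\cK(z)|$ times the energy of $u$ on the edges forming $\cK(z)$. Also $\cE_\Lambda(u-\hat u)\leq2D\sum_z(u(z)-\hat u(z))^2$. Hence
\[
\cE_\Lambda(\hat u)\leq C\sum_{z\sim z'}|\cK(z)|^2\,(u(z)-u(z'))^2,
\]
and Minkowski's inequality gives $\E\,\cE_\Lambda(\hat u)^p\leq Cr^p$.

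Since $u$ changes by at most $1$ along an edge, $\hat u(y)-\hat u(x)\geq r-|\cK(y)|$. So, outside an event of probability $Ce^{-r/2}$, we have $R_B(x,y)\geq r^2/(4\cE_\Lambda(\hat u))$. Using $2^{-s/T}\leq Cs^{-p}$, the right-hand side of \eqref{shorted} is therefore at most $C(1+r)^{-p}$.
\end{proof}

\begin{lemma}\label{range}
Suppose Assumption \ref{a2} holds. For each $k>k_0$ and $x\in V$, almost surely $e_x$ lies in the range of $\cL-k^2$.
\end{lemma}

\begin{proof}
We have $\|\psi^\Lambda\|^2\leq\sum_yw_y|\psi^\Lambda(y)|^2$, where $w_y=\xi_y+\theta\ell_y/\cos^2k\ell_y$. The variable $w_y$ has a finite moment of some positive order. So, for small $s>0$, H\"older's inequality gives
\[
\E\|\psi^\Lambda\|^{2s}\leq C\sum_y\left(\E|\psi^\Lambda(y)|^{1/2}\right)^{4s}.
\]
By Lemma \ref{trapdecay} with $p$ large and the volume bound, this is bounded uniformly in $\Lambda$. Let $\Lambda\uparrow V$. By Fatou's lemma, almost surely some subsequence of $(\psi^\Lambda)$ is bounded in $L^2(\nu)$. Any weak limit of that subsequence satisfies \eqref{reduce}.
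\end{proof}

We can now prove the main result of this section, by adapting the argument of \cite{SW} to a potential that depends on the energy.

\begin{propn}\label{trapresult}
Suppose Assumption \ref{a2} holds. Then, for every $\theta>0$, the spectrum of $\cL$ in $(k_0^2,\infty)$ is almost surely pure point.
\end{propn}

\begin{proof}
Fix $x$, and display the dependence on $\ell=\ell_x$. Let $\mu_\ell$ be the symmetrisation of the spectral measure of $\sqrt{\cL}$ for $e_x$. For $\im z>0$, set
\[
F_\ell(z):=\int\frac{\mu_\ell(dt)}{t-z}=z\,\langle e_x,(\cL-z^2)^{-1}e_x\rangle.
\]
The tooth at $x$ enters \eqref{reduce} as a rank-one term. Hence
\begin{equation}\label{herglotz}
-1/F_\ell(z)=\gamma(z)+\theta\tan z\ell,
\end{equation}
where $\gamma:=-1/F_0$ does not depend on $\ell$. Both terms on the right map the upper half-plane to itself. Define
\[
N:=\left\{k>k_0:\ \limsup_{\kappa\downarrow0}\kappa^{-1}\im\gamma(k+i\kappa)=\infty\right\}.
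\]

We first check that $N$ is almost surely Lebesgue-null. By Lemma \ref{range} and Fubini's theorem, almost surely $\int(t-k)^{-2}\mu_\ell(dt)<\infty$ for almost every $k>k_0$. For such $k$ we have $\im F_\ell(k+i\kappa)=O(\kappa)$. As $F_\ell(k+i0)\neq0$ for almost every $k$, \eqref{herglotz} gives $\im\gamma(k+i\kappa)=O(\kappa)$ for almost every $k>k_0$.

Next, the continuous part of $\mu_\ell$ gives no mass to $(k_0,\infty)\setminus N$. Indeed, let $k$ be in this set, with $\cos k\ell\neq0$. Then $\im(-1/F_\ell(k+i\kappa))=O(\kappa)$, and so $-1/F_\ell(k+i\kappa)=c+O(\kappa)$ for some real $c$. If $c=0$, then $k$ is an atom of $\mu_\ell$. If $c\neq0$, then $\im F_\ell(k+i\kappa)\to0$, and the set of $k$ with this property is $\mu_\ell$-null.

We now show that $\mu_\ell(N)=0$ for almost every $\ell$. Fix $z=k+i\kappa$ with $k,\kappa>0$, and let
\[
\Phi(\tau):=\im\frac{-1}{\gamma(z)+\theta\tan\tau},\qquad\im\tau>0.
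\]
This is a positive harmonic function of $e^{2i\tau}$ in the unit disc. So its mean over a horizontal period is $\Phi(i\infty)\leq1/\theta$. For $0<\ell_1\leq\ell\leq\ell_2$, Harnack's inequality in the half-plane gives $\Phi(z\ell)\leq(\ell_2/\ell_1)\Phi(k\ell+i\kappa\ell_2)$. Therefore
\[
\int_{\ell_1}^{\ell_2}\im F_\ell(k+i\kappa)\,d\ell\leq\frac{\ell_2}{\ell_1\theta}\left(\ell_2-\ell_1+\frac\pi k\right),
\]
uniformly in $\kappa$. Hence the measure $\int_{\ell_1}^{\ell_2}\mu_\ell\,d\ell$ is absolutely continuous on $(0,\infty)$, and does not charge $N$. Since $N$ does not depend on $\ell_x$, and $\ell_x$ has a density, we conclude that $\mu_{\ell_x}$ is almost surely purely atomic on $(k_0,\infty)$.

Finally, the vectors $e_x$, $x\in V$, together generate $L^2(\nu)$ under $\cL$. To see this, suppose $\varphi$ is orthogonal to all their cyclic subspaces. Then both $\varphi$ and $(\cL-z^2)^{-1}\varphi$ vanish on $V$. By the equation at each vertex, the derivative of the latter function vanishes at the base of each tooth. Integrating by parts, $\varphi_x$ is orthogonal to $\cos z(\ell_x-\cdot)$ for every $z$ with $\im z>0$, and so $\varphi=0$.
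\end{proof}

\begin{example}
Let $G$ be the gasket or carpet graph of Example \ref{examples}(i). Let $\xi\geq1$ be a landscape with $\mathbf{P}(\xi_x>u)\sim u^{-\alpha}$, as in \cite{CHK}, and let $\ell_x$ be uniform on $[0,\bar\ell\,]$. Then $\|\rho\|=2/\bar\ell$. So, however small $\theta$ is, the spectrum is pure point above $C/\bar\ell^{\,2}$, where $C$ depends only on the maximal degree.
\end{example}

\end{document}
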